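\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem{example}[thm]{Example}

\begin{document}

\title{Counting minimal configurations of curves on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a collection of essential curves on a compact surface, with
self-intersection number $n$ and word length $L$, has at most $1.95^{n}C^{L}$
minimal configurations, where $C$ is an absolute constant. Neither primitivity
nor orientability is assumed. The case of arcs in a disc proves Knuth's
conjecture on the number of arrangements of pseudolines.
\end{abstract}
\maketitle

Let $M$ be a compact $1$--manifold and let $F$ be a compact connected surface.
We consider general position immersions $f\colon M\to F$ with
$f^{-1}(\partial F)=\partial M$, and all homotopies and isotopies will fix the
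boundary. An immersion is {\em minimal} if no immersion homotopic to it has
fewer double points. Its {\em configuration} is the ambient isotopy class of
its image. Hass and Scott \cite{HS} proved that a primitive closed curve on an
orientable surface has finitely many minimal configurations. Their argument
makes a binary choice for each orbit of triangles in the universal cover, so
for a curve with $n$ double points it gives a bound whose exponent can be of
order $n^{3/2}$. In this paper we remove their hypotheses and obtain a bound
which is exponential in $n$, with base less than $2$.

The number of configurations has been studied most when $F$ is a disc and $M$
consists of $k$ arcs which cross pairwise, so that $n=\binom k2$. It is then
the number $B_k$ of simple arrangements of $k$ pseudolines. In 1992 Knuth
\cite{Kn} proved that $B_k\le 3^{n+o(n)}$ and conjectured that
$B_k\le 2^{n+o(n)}$. His bound was improved by Felsner \cite{Fe} and by Felsner
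and Valtr \cite{FV}. The best previous result known to us is due to Dallant
\cite{D}, who showed that $\log_2B_k\le0.6496k^2$ for large $k$. This is a
bound of about $2.46^n$. In the other direction, Cort\'es K\"uhnast, Dallant,
Felsner and Scheucher \cite{CDFS} showed that $\log_2B_k\ge 0.2721k^2$ for
large $k$.

If $F$ has boundary, a {\em cut system} $\Gamma$ is a collection of disjoint
proper arcs, missing $f(\partial M)$, which cut $F$ into a disc. If $F$ is
closed, a cut system is a chain of simple closed curves
$\gamma_1,\gamma_2,\dots$ which cut $F$ into a disc. Here consecutive curves
cross once and all other pairs are disjoint. Every closed surface except the
sphere has such a chain, as one sees by plumbing a row of annuli, with the
first replaced by a M\"obius band in the non-orientable case. The {\em length}
of $f$ is the least number of arcs into which $\Gamma$ cuts an immersion
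homotopic to $f$ and in general position with $\Gamma$. For a closed curve on a
surface with boundary, this is the length of its cyclically reduced word in the
basis dual to $\Gamma$.

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let
$f\colon M\to F$ be a minimal immersion with $n$ double points, none of whose
closed components is nullhomotopic, and let $L$ be its length with respect to
some cut system. Then the minimal immersions homotopic to $f$ have at most
\[
1.95^{\,n}\,C^{L}
\]
configurations. In particular $\log_2B_k\le 0.482k^2$ for all large $k$, and
Knuth's conjecture holds.
\end{thm}

After reducing to the disc, we will color the arcs with three colors according
to their directions. A crossing of different colors contributes a factor of
$8/5$ to the count, and a crossing of equal colors a factor of $5$. When all
the arcs cross, at most about two thirds of the crossings can be of the first
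kind, which is not enough. However, if the colors are chosen separately in each
small part of the disc, the proportion can be brought up to $3\sqrt3/2\pi$.
Accordingly we put
\[
\theta=\frac{3\sqrt3}{2\pi}=0.8269\ldots,\qquad
c=(8/5)^{\theta}\,5^{1-\theta}=1.9486\ldots.
\]

\medskip
\noindent{\em Proof of Theorem \ref{main}.}
Fix $2k$ points on the boundary of a disc. An {\em arrangement} consists of $k$
embedded arcs in general position, called {\em chords}, which join these points
in pairs, any two chords crossing at most once. We count arrangements up to
isotopy, and let $a(k,n)$ be the number with $n$ crossings. We use some
standard facts about them. The pairing of the ends determines which chords
cross. Two points on the same side of every chord lie in the same face. An
arrangement is determined by the pairing and the order of the crossings along
each chord. Hence it is also determined by the pairing together with the
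knowledge, for every three mutually crossing chords, of which of the two
possible triangles they form.

\begin{claim}\label{cut}
The number of configurations in Theorem \ref{main} is at most $2^La(L,n)$.
\end{claim}

\begin{proof}
Let $g$ be minimal and homotopic to $f$. Move $g$ by an ambient isotopy so that
the number $w(g)$ of its crossings with $\Gamma$ is least, and let $P$ be the
disc obtained by cutting along $\Gamma$. The arcs of $g$ in $P$ form an
arrangement, since otherwise straightening them would remove double points. We
show that there are $L$ of them.

Suppose that $F$ has boundary, and that some chord has both ends on one side of
$P$ coming from $\Gamma$. Choose such a chord $\lambda$ with its ends
innermost. It cuts off a $2$--gon embedded in $F$, and any other chord meeting
this $2$--gon runs across it from $\Gamma$ to $\lambda$. Pushing $\Gamma$ over
the $2$--gon reduces $w(g)$, a contradiction. So the words read from the
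crossings with $\Gamma$ are reduced, and cyclically reduced for closed
components. Thus there are $L$ chords, and the number of ends on each side of
$P$ depends only on $f$.

Now suppose that $F$ is closed. We first show that $w(g)$ is unchanged by a
triangle move, which slides an arc of $g$ over a double point. The move takes
place in a disc $U$ which meets $g$ in three arcs. The arcs of $\Gamma\cap U$
form an arrangement with no three mutually crossing chords, so this arrangement
is determined by its pairing. Identify $U$ with a round disc in such a way that
the straight chords joining the ends of $g\cap U$ form the new triangle, and
straighten $\Gamma\cap U$ as well. This carries out the move and changes
$\Gamma$ by an isotopy, without adding crossings. So the move cannot increase
$w(g)$, and neither can its inverse.

De Graaf and Schrijver \cite{GS} proved that a general position system of
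closed curves on any triangulable surface can be changed, by isotopies,
triangle moves and removals of empty $1$--gons and $2$--gons, into a system in
which each curve and each pair of curves has the least number of crossings
allowed by homotopy. Apply this to $g\cup\Gamma$. As $g$ is minimal, it
undergoes only isotopies and triangle moves. As $\Gamma$ has no $1$--gons,
$2$--gons or triangles, it undergoes only isotopies. It follows that $w(g)=L$,
and that $g$ meets each $\gamma_i$ in the least possible number $L_i$ of
points, where $\sum L_i=L$. Each $\gamma_i$ consists of at most two edges of
$\Gamma$, so there are at most $\prod(L_i+1)\le2^L$ ways to distribute these
points among the edges.

In both cases, the numbers of points on the edges of $\Gamma$ and the
arrangement in $P$ determine the configuration.
\end{proof}

An arrangement is {\em complete} if every two chords cross. Its chords are then
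cyclically ordered, the $i$th joining the ends $i$ and $i+k$. Given any $k$
consecutive ends, it can be drawn as a {\em wiring diagram}, in which the
chords are graphs of functions of time and the given ends are on the left
\cite{Go}.

Cut the cyclic sequence of chords into intervals, and use a wiring diagram
which starts at one of the cuts. The $i$th {\em strand} of an interval is the
path which always follows its $i$th highest chord. Consecutive strands
{\em touch} at the crossings of chords of that interval. Pulling the strands
apart at all such points yields the {\em smoothing}, which does not depend on
the choice of starting cut. It is an arrangement in which strands of the same
interval are disjoint. Two strands of different intervals cross exactly once,
because all their crossings have the same direction. The original arrangement
can be recovered from the smoothing if we mark, in order along each edge, the
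touchings with the strand above and with the strand below.

A {\em coloring} is a division of the chords into three intervals, which may be
empty. In the next claim, the description of an arrangement by upward and
downward crossings goes back to Felsner \cite{Fe}. The idea of reading a
description in both directions was used by Felsner and Valtr \cite{FV}, who
applied it to the path of a single pseudoline.

\begin{claim}\label{color}
Let $A_0$ be a colored complete arrangement, and let $\Delta$ be a disc in the
interior of its disc, with $\partial\Delta$ meeting $A_0$ transversely in
$\ell$ points. Suppose that $\Delta$ contains $m$ crossings of different colors
and $r$ crossings of equal colors. Let $\mathcal A$ be the set of complete
arrangements in which every chord agrees outside $\Delta$ with the
corresponding chord of $A_0$. Then
\[
|\mathcal A|\le 18^{\ell}\,(8/5)^m\,5^r .
\]
\end{claim}

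\begin{proof}
We may assume that $\ell>0$. The same pairs of chords cross in $\Delta$ for
every $A\in\mathcal A$, so $m$ and $r$ do not depend on $A$. As the complement
of $\Delta$ is connected, we also have the following.
\begin{itemize}
\item[$(*)$] The side of each chord on which a given point outside $\Delta$
lies does not depend on $A$.
\end{itemize}
We will give each $A$ a weight, show that the weights sum to at most $1$, and
then bound each weight from below. We first describe the smoothing $T$ of $A$,
and then the touchings.

Fix a color, and use the wiring diagram in which it is the middle interval. The
chords of a second color descend across it, and those of the third ascend.
These crossings divide the strands of the fixed color into {\em segments}. For
a segment, let $x$ be the number of descending chords below it and $y$ the
number of ascending chords above it. Both start at $0$, and one of them
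increases by $1$ from each segment to the next. A {\em cluster} is a nonempty
set consisting of all segments with given $(x,y)$. Two strands can touch only
along segments in the same cluster.

At any one time, a higher strand has $x$ at least as large, and $y$ at most as
large, as a lower strand. It follows that among segments with the same value of
$x+y$, the value of $y$ is nondecreasing as we pass to lower strands. Indeed,
choose a point on each of two such segments. If the point on the higher strand
occurs first, compare the values of $y$, and otherwise compare the values of
$x$. Hence the segments of a cluster lie on consecutive strands, and those
which end with an increase of $y$ lie below those which end with an increase of
$x$.

For a cluster $S$, let $j$ be the number of its segments, and let $q$ be the
number whose right end is in $\Delta$. By $(*)$, whether the $t$th segment of a
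given strand ends in $\Delta$, and how it ends if it does not, are independent
of $A$. Thus if we construct the strands in order of increasing $x+y$, there
are at most $q+1$ ways to continue each cluster. The choices determine $T$,
since each triangle in $T$ has a side of the fixed color. Therefore
\begin{equation}\label{one}
\sum_T\ \prod_{S}\frac1{q+1}\le1,
\end{equation}
where $T$ runs over the smoothings of members of $\mathcal A$, and $S$ runs
over the clusters of the fixed color.

Next fix $T$. Number the segments of a cluster $1,\dots,j$ from the top, and
write $s_i$ for a touching of segments $i$ and $i+1$. The touchings in the
cluster form a word, which is well defined up to commuting $s_i$ with $s_{i'}$
when $|i-i'|\ge2$. Take the lexicographically first such word, so that $s_i$ is
never immediately followed by $s_{i'}$ with $i'\le i-2$. We convert this word
into the motion of a pointer which starts on segment $1$. For each letter $s_i$
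in turn, the pointer moves down one step at a time until it is on segment
$i+1$, and then moves up to segment $i$. We say that this upward move
{\em performs} the letter. After the last letter, the pointer moves down to
segment $j$. At each stage every segment has a {\em current edge}, namely the
edge of $A$ which follows the touchings performed on it so far, and a
{\em current chord} which contains this edge.

The {\em forward question} at a stage asks whether there is an upward move
next. The answer is yes exactly when the current edge at the pointer ends by
touching the segment above. For if the pointer moves down, it can only return
by ending this edge at a touching with the segment below. Call the question
{\em open} if this edge ends in $\Delta$, the pointer is on a segment $i>1$,
and current chord $i$ is below current chord $i-1$ at the left end of the
diagram.

Ask the forward questions for all clusters of the fixed color, in order of
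increasing $x+y$. The answers determine the words. At each stage, the earlier
answers determine the current chords and the number of crossings which each has
passed. So by $(*)$ they determine whether the edge at the pointer ends in
$\Delta$, and how it ends if it does not. Also, a chord can cross upward only
over a chord which started above it. Thus the earlier answers determine whether
a question is open, and determine its answer if it is not.

The {\em backward question} at a stage asks whether the stage was reached by an
upward move. Call it open if the edge at the pointer begins in $\Delta$, the
pointer is on a segment $i<j$, and current chord $i$ is below current chord
$i+1$ at the left end of the diagram. The preceding discussion applies to the
backward questions when they are asked in the reverse order.

For a cluster with $j$ segments, define $e$ and $p$ by the table
\[
\begin{array}{c|ccc}
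 & j\le2 & j=3 & j\ge4\\ \hline
e&0&1&2\\
p&2/11&1/5&0.23
\end{array}
\]
Give an open question the factor $p$ if its answer is yes, and $1-p$ if it is
no. In either direction, the product of these factors, summed over the possible
systems of words of the fixed color, is at most $1$. By the Cauchy--Schwarz
inequality, the same holds for the geometric mean of the forward and backward
products. Suppose that $S$ has $\rho$ touchings in $\Delta$, so that it has
$\rho$ open questions with answer yes in each direction. Let $\nu$ be the total
number of its open questions with answer no, and put
\[
W(S)=(q+1)^{-1/3}\,p^{\rho}\,(1-p)^{\nu/2}.
\]
Now $A$ is determined by $T$ and the words of the three colors. Summing first
over the words, and then applying H\"older's inequality to the three instances
of \eqref{one}, we obtain
\begin{equation}\label{two}
\sum_{A\in\mathcal A}\ \prod_S W(S)\le1,
\end{equation}
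where the product is over the clusters of all three colors.

To estimate $\nu$, attach to each move the backward question just before it and
the forward question just after it. This accounts for every open question, as
the pointer starts on segment $1$ and finishes on segment $j$.

An upward move has at most $e$ open questions attached, since one of the two is
not open for the letter $s_1$ and the other is not open for $s_{j-1}$. If the
touching performed is outside $\Delta$, an attached question can be open only
if its edge crosses $\partial\Delta$. There are at most $\ell$ such questions
for each color.

A downward move has at most one open question attached, since its two questions
require opposite orders for the same two chords. To count these moves, note
that segments $i$ and $i+1$ of a cluster are separated by no strand, and so
border a common face of $T$. The touchings $s_i$ divide this face into a row of
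closed {\em regions}. The downward moves from $i$ to $i+1$ alternate with the
letters $s_i$, and correspond bijectively to these regions. Each region
contains the current edges on segments $i$ and $i+1$ at the time of its move.
The regions for a given color are distinct faces of the arrangement obtained by
smoothing only the other two colors, so at most $\ell$ of them meet
$\partial\Delta$. If any other region has an open question attached to its
move, it lies inside $\Delta$. Then either it ends at a touching in $\Delta$,
or it is the last in its row and both segments end in $\Delta$. A cluster has
at most $\rho+(q-1)_+$ such regions, where $(q-1)_+=\max(q-1,0)$.

Adding these estimates and subtracting the $2\rho$ answers yes, we find that
\[
\nu\le (q-1)_++(e-1)\rho+b,
\]
where the numbers $b\ge0$ have sum at most $2\ell$ over the clusters of one
color. The three values of $p$ all satisfy $p(1-p)^{(e-1)/2}\ge1/5$. We also
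have
\begin{equation}\label{three}
(q+1)^{1/3}(1-p)^{-(q-1)_+/2}\le(8/5)^{q/2}
\end{equation}
if $q\le1$, or $q=j$, or $q\ge4$. This is trivial for $q=0$. In the cases
$q=1$, $q=j=2$, $q=j=3$ and $q=4$, the left side is less than $1.260$, $1.595$,
$1.985$ and $2.531$ respectively, while the right side is at least $1.264$,
$1.6$, $2.023$ and $2.56$. Each further increase of $q$ multiplies the left
side by less than $1.22$.

In the remaining cases $q$ is $2$ or $3$ and $q<j$, and \eqref{three} holds
with an extra factor of $2$. Such a cluster has two consecutive segments of
which just one ends in $\Delta$. The last region between them meets
$\partial\Delta$, so there are at most $\ell$ such clusters of each color.

Over all three colors $\sum q=2m$ and $\sum\rho=r$. Hence every term of
\eqref{two} is at least $(0.77/2)^{3\ell}(8/5)^{-m}5^{-r}$, which proves the
claim.
\end{proof}

Good colorings will come from the next claim. It is a form of Sas's theorem on
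inscribed hexagons \cite{Sa}, and we include his averaging argument.

\begin{claim}\label{sas}
Let $v_1,\dots,v_d$ be vectors in the plane with $\det(v_i,v_j)\ge0$ for $i<j$.
Then the cyclic sequence $1,\dots,d$ can be cut into three intervals so that
the pairs in different intervals contribute at least a fraction $\theta$ of
$\sum_{i<j}\det(v_i,v_j)$.
\end{claim}

\begin{proof}
We may discard zero vectors and assume that the others span the plane. Their
arguments are then nondecreasing and lie in an interval of length $\pi$. So
$v_1,\dots,v_d,-v_1,\dots,-v_d$ are the successive edges of a convex polygon
$X$, which we take to be symmetric about the origin. Its area is
$|X|=\sum_{i<j}\det(v_i,v_j)$. A symmetric hexagon whose vertices are vertices
of $X$ determines three intervals, and its area is the contribution of the
pairs in different intervals.

Rotate and scale so that $(1,0)$ is a point of $X$ farthest from the origin.
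Parametrize $\partial X$ as $(\cos t,y(t))$, with $y(t+\pi)=-y(t)$, so that
$|X|=\int_0^{2\pi}y(t)\sin t\,dt$. The symmetric hexagon with vertices at
$t_i=t+i\pi/3$ has area $\frac{\sqrt3}2\sum_{i=1}^6y(t_i)\sin t_i$, whose mean
value is $\theta|X|$. Finally, a hexagon with vertices
$\pm z_1,\pm z_2,\pm z_3$ on $\partial X$ has area
$\sum_{i<j}|\det(z_i,z_j)|$. This is convex in each $z_i$, so the $z_i$ can be
moved to vertices of $X$ without reducing it.
\end{proof}

We apply these two claims on small squares where a height function is nearly
affine. This way of localizing a count of tilings is taken from Cohn, Kenyon
and Propp \cite{CKP}.

\begin{claim}\label{dense}
For every $\varepsilon>0$, we have $a(k,n)\le c^n\exp(\varepsilon k^2)$ for all
sufficiently large $k$ and all $n$.
\end{claim}

\begin{proof}
We will choose in turn a large integer $d$, a small $\eta>0$ and a small
$\delta>0$, and then let $k$ be large. Constants in $O_d(\cdot)$ depend only on
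$d$, and those in $O(\cdot)$ may also depend on $\delta$.

There are at most $(2k)^k$ pairings, so it suffices to count arrangements with
a fixed pairing. If two adjacent ends belong to disjoint chords, add a collar
to the disc and cross these chords there. Repeat this as long as possible. Then
the function sending an end $i$ to its partner in the range $(i,i+2k)$ is
increasing, so it is translation by $k$. Thus one fixed collar makes all our
arrangements complete.

Divide the chords into $d$ intervals, called {\em classes}, of sizes
$k_i\le\lceil k/d\rceil$, and pass to the smoothing. It has at most $k^2$
edges, and at most $k^2/d$ marks are needed to recover the arrangement. So the
number of arrangements with a given smoothing is at most
\[
\sum_{t\le k^2/d}2^t\binom{k^2+t}{t}.
\]
Choose $d$ so that this is less than $\exp(\varepsilon k^2/2)$ for large $k$.
It remains to count the smoothings.

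Let $u_i$ be the unit vector with argument $\pi i/d$, for $1\le i\le d$. For a
face of the smoothing, let $kh_i$ be the number of strands of class $i$ above
it, and associate to the face the point $\sum h_iu_i$. The four faces at a
crossing of classes $i$ and $j$ give the vertices of a rhombus with sides
$u_i/k$ and $u_j/k$. By the standard duality (see \cite{E,Ke}), this is a
bijection from the arrangements having the pairing of our smoothings to the
tilings of the convex polygon $Z=\sum[0,k_i/k]u_i$ by such rhombi. The strands
are recovered by joining the midpoints of opposite sides of the rhombi. The
rhombi coming from the collar are the same in all our tilings. The others, at
most $n$ in number, cover a fixed set $\Omega$, whose boundary lies in a closed
path of $2k$ edges and so of length $2$. The function $h=(h_1,\dots,h_d)$
extends affinely over each rhombus, and then over $[-1,1]^2$ by nearest point
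projection to $Z$. Its Lipschitz constant is $O_d(1)$.

Call a square of side $s$ {\em flat} if $h$ differs on it from some affine map
by less than $\delta s$. Divide $[-1,1]^2$ into a grid of squares of side $s$.
A Lipschitz map is differentiable almost everywhere, so for any one such map
the total area of the squares which are not flat tends to zero with $s$.
Flatness is an open condition in the uniform topology, and the maps to
$[0,1]^d$ with a given Lipschitz bound form a compact set. Hence there is a
finite set of values $s<\delta$, depending only on $d$ and $\delta$, such that
each of our tilings has one for which the squares which are not flat have total
area less than $\delta$.

Choose such an $s$ for each tiling. Group the tilings according to $s$, the
rhombi which meet the grid lines, and the values of $h$ on these rhombi. There
are $O(k)$ such rhombi, so there are $k^{O(k)}$ groups. Fix a group and one
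tiling in it. For each square $Q$ of the grid, let $n_Q$ be the number of
rhombi of this tiling in the interior of $Q$. We bound the number of ways in
which the members of the group fill $Q$.

Any of these fillings can be substituted into the fixed tiling to give a tiling
of $Z$. Outside $Q$ each strand is unchanged, since the values of $h$ on a
rhombus identify the strands through it. Make the resulting arrangements
complete by crossing the strands within each class in a fixed collar outside
$Z$. Then Claim \ref{color} applies, with $\Delta$ a slight enlargement of
$Q\cap Z$ and $\ell=O(k)$. Thus for any division of the classes into three
intervals, the number of fillings is at most
\begin{equation}\label{four}
(8/5)^{m}\,5^{\,n_Q-m}\exp O(k),
\end{equation}
where $m$ of the $n_Q$ rhombi are crossings of different colors.

A square disjoint from $\Omega$ has only one filling. The squares which meet
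$\partial\Omega$ or are not flat contain $O_d(\delta k^2)$ rhombi altogether,
so by \eqref{four} they contribute a factor $\exp(O_d(\delta k^2)+O(k))$.

Now let $Q$ be a flat square in $\Omega$. Let $g$ be an affine map
approximating $h$ on $Q$, and let $v_i$ be the gradient of $g_i$, so that
$|v_i|=O_d(1)$. For $i<j$, let $n_{ij}$ be the number of rhombi inside $Q$ with
sides parallel to $u_i$ and $u_j$. The form $dh_i\wedge dh_j$ has integral
$1/k^2$ over each rhombus of this type, and vanishes on the other types. By
Stokes' Theorem,
\[
\int_Q(dh_i\wedge dh_j-dg_i\wedge dg_j)
=\int_{\partial Q}\big((h_i-g_i)\,dh_j-(h_j-g_j)\,dg_i\big)=O_d(\delta s^2).
\]
So for large $k$ we have $n_{ij}/(ks)^2=\det(v_i,v_j)+O_d(\delta)$. In
particular, these determinants are nonnegative up to an error $O_d(\delta)$.
The $v_i$ are bounded, so compactness shows that if $\delta$ is small enough in
terms of $d$ and $\eta$, we can replace them by vectors satisfying
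\[
\det(v_i,v_j)\ge0,\qquad |n_{ij}/(ks)^2-\det(v_i,v_j)|<\eta
\]
for all $i<j$. Claim \ref{sas} now provides a coloring with
$m\ge\theta n_Q-d^2\eta(ks)^2$. By \eqref{four}, the square $Q$ has at most
$c^{n_Q}5^{d^2\eta(ks)^2}\exp O(k)$ fillings.

The numbers $n_Q$ for squares in $\Omega$ have sum at most $n$. Multiplying
over the squares and summing over the groups, we find that the number of
smoothings is at most
\[
c^n\exp\big(O_d((\eta+\delta)k^2)+O(k\log k)\big).
\]
The claim follows on taking $\eta$ and $\delta$ small enough.
\end{proof}

To finish, we must replace the error $\varepsilon k^2$ by a constant times $k$.
We use Frederickson's division of planar graphs \cite{Fr} in the following
form. There is an absolute constant $K\ge2$ such that, for any $R\ge1$, the
vertices of a planar graph with $n$ vertices and degrees at most $4$ can be
partitioned into at most $K(1+n/R^2)$ sets, each having at most $KR^2$ vertices
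and joined to the rest of the graph by at most $KR$ edges.

Take an arrangement with $k\ge1$ chords and $n$ crossings, and apply this to
the graph formed by the crossings and the edges between them. Split each set
into the components of the subgraph which it spans. At most $2k$ components
contain the first or last crossing of a chord, and we put a small disc around
each crossing in these. For every other component, take a thin regular
neighborhood and fill in its holes. This gives a disc whose boundary meets only
edges leaving that component. Any two of our discs are disjoint or nested, and
we keep the outermost ones. They contain all the crossings. If the $i$th disc
meets the arrangement in $k_i$ arcs, then $k_i\le KR$ and
\[
\sum k_i\le E:=K^2(R+n/R)+4KR^2k.
\]
Shrink each disc to a point and add the boundary circle. We obtain a connected
planar map with at most $E+3k$ edges, rooted at a fixed boundary edge. By
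Tutte's formula \cite{T}, there are at most $12^t$ rooted planar maps with $t$
edges, so at most $2\cdot12^{E+3k}$ maps arise. The arrangement is determined
by this map and the arrangements in the discs.

Given $\varepsilon>0$, Claim \ref{dense} yields a constant $K_\varepsilon$ such
that
\[
\sum_{n'}a(k',n')\,c^{-n'}\le\exp(\varepsilon k'^2+K_\varepsilon k')
\]
for all $k'\ge1$, as the sum has at most $k'^2$ nonzero terms. Applying this to
each disc gives
\[
a(k,n)\le 2\cdot12^{E+3k}\,c^n\exp\big((\varepsilon KR+K_\varepsilon)E\big).
\]
The logarithm of the right side is an affine function of $n$ and $k$, in which
the coefficient of $n$ is
\[
\log c+\varepsilon K^3+K^2(K_\varepsilon+\log12)/R.
\]
Choose $\varepsilon$ and then $R$ to make this less than $\log1.95$. Then
$a(k,n)\le1.95^nC_0^k$ for an absolute constant $C_0$, and Claim \ref{cut}
gives the required bound with $C=2C_0$. The statement about $B_k$ follows since
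$B_k=a(k,\binom k2)$ and $\frac12\log_21.95<0.482$. \qed

\begin{rem}
On a fixed surface, the theorem gives an exponential bound which does not
mention length. Suppose that $M$ has $\mu$ components, and enlarge
$f(M)\cup\partial F$ to the $1$--skeleton of a cell structure. A spanning tree
of the dual graph yields a system of loops through one point, or of arcs if $F$
has boundary, which cuts $F$ into a disc and whose members each cross every
edge at most twice. There are finitely many such systems up to homeomorphism,
so some cut system runs along this one a bounded number of times. For that cut
system, $L$ is at most a constant times $n+\mu$. Thus there are at most
$C_F^{\,n+\mu}$ configurations, where $C_F$ depends only on $F$.
\end{rem}

We end with two examples of exponential growth. The first shows that Knuth's
problem already arises for the curves considered in \cite{HS}.

\begin{example}\label{single}
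A primitive closed curve on an orientable surface with $n=\binom k2$, $L=k$ and
exactly $B_k$ minimal configurations.
\end{example}

Take a complete arrangement of $k$ oriented chords. For each $i$ modulo $k$,
attach an untwisted band to the disc, leading from the end of chord $i$ to the
start of chord $i+1$. The chords join up to form a closed curve. It represents
the primitive element $x_1x_2\cdots x_k$, where $x_i$ is the generator given by
the $i$th band. By the proof of Claim \ref{cut}, every minimal immersion in
this homotopy class can be isotoped to cross each band once. So the minimal
configurations are those given by complete arrangements.

If we leave the crossing of chords $i$ and $j$ along chord $i$ and follow the
curve until it returns, we trace a loop homologous to
$x_i+x_{i+1}+\dots+x_{j-1}$. This class determines the ordered pair $(i,j)$.
Hence the configuration determines the order of the crossings on each chord,
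and different arrangements give different configurations. By the lower bound of
\cite{CDFS}, the number $1.95$ in Theorem \ref{main} cannot be replaced by
$1.458$.

\begin{example}
Curves on a punctured torus with $n=3k^2$, $L=4k$ and at least $2^{n/3}$
minimal configurations.
\end{example}

Let $a$ and $b$ be a basis for the fundamental group, and take $k\ge2$ parallel
copies of each of the simple curves $a$, $b$ and $ab$. (The case $k=1$ appears
in \cite{HS}.) Place them so that they divide the torus into $k^2$ hexagons and
$2k^2$ triangles, with the puncture in a hexagon. The $k^2$ triangles which
point in one direction are disjoint, so we can make triangle moves on any
subset of them. An ambient isotopy preserves the order of each family of
parallel curves, and the cyclic order in which each curve meets the others.
These cyclic orders show which moves were made, so the $2^{k^2}$ configurations
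are distinct.

\begin{rem}
We have not determined the best base in Theorem \ref{main}. By Example
\ref{single} it lies between $1.458$ and $1.95$, and numerical work on rhombus
tilings \cite{W} suggests a value near $1.76$. The factor $C^L$ is negligible
when $n/L$ is large, but it matters for curves with $n$ comparable to $L$, such
as those which wind many times around an annulus. We do not know whether it can
be omitted.
\end{rem}

\end{document}
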